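\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{fact}[thm]{Fact}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\w}{\mathbf w}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Def}{Def}

\title{On the VC-density of semialgebraic set systems}
\author{Claude}
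\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every real algebraic number is, up to adding an integer, the VC-density of a semialgebraic set system. Hence Chernikov's conjecture that VC-densities are rational fails in the real field itself, and also in the complex field. The main tool is a sharp sum-product inequality of Brunn--Minkowski type.
\end{abstract}

\section{Introduction}

Let $\cS$ be a family of subsets of a set $V$. Its \emph{shatter function} and \emph{VC-density} are
\[
\pi_\cS(t)=\max_{A\subseteq V,\ |A|=t}|\{S\cap A:S\in\cS\}|,
\qquad
\vc(\cS)=\limsup_{t\to\infty}\frac{\log\pi_\cS(t)}{\log t}.
\]
We call $\cS=\{S_b\subseteq\RR^m:b\in Y\}$ \emph{semialgebraic} when $Y\subseteq\RR^n$ and $\{(a,b):b\in Y,\ a\in S_b\}$ are semialgebraic sets. This paper is about which exponents such families can have.

\begin{thm}\label{thm:main}
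Let $\alpha$ be a real algebraic number and $\lambda$ a real transcendental number. For every sufficiently large integer $N$ there is a semialgebraic set system $\cS$ with
\[
\pi_\cS(t)=t^{\alpha+N+o(1)}.
\]
The members of $\cS$ are finite sets, and $\cS$ is defined by polynomial equations with coefficients in $\ZZ[\lambda]$. The same equations over $\CC$ define a set system with the same exponent.
\end{thm}

VC-density in first-order structures was studied systematically by Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko~\cite{adhms}. They showed that it can be fractional in the real field, where the Szemer\'edi--Trotter theorem produces the value $4/3$. The following conjecture of Chernikov is recorded in~\cite[Conjecture 1.3]{bt}.

\begin{conj}\label{conj}
Let $\cS$ be a set system with $n$ parameter variables, definable in an NIP structure.
\begin{enumerate}[label=(\alph*)]
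\item The number $\vc(\cS)$ is rational.
\item In an o-minimal structure, it lies in a finite set of rationals depending only on $n$.
\item In a weakly locally modular o-minimal structure, it is an integer.
\end{enumerate}
\end{conj}

Basit and Tran~\cite{bt} proved (c) for expansions of $(\RR;+,<)$ by showing that semilinear shatter functions have order $t^s$ with $s$ an integer. They identified the semialgebraic case as the obstacle to (a) and (b). Theorem~\ref{thm:main} refutes both parts in that case. Since it also applies to $(\CC;+,\times)$, the failure of (a) does not depend on the order.

The difficulty is that exact exponents in incidence geometry are rarely known. For example, the exponent in the planar unit distance problem is now known to lie strictly between $1$ and $4/3$~\cite{remarks,sawin,openai}, but its value is open. We know of no earlier semialgebraic set system whose VC-density was proved irrational.

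Our upper bounds come from a sum-product inequality. For $F,G\ge0$ and $R\ge4$, put
\[
\Phi(F,G)=(\sqrt F+\sqrt G)^2,\qquad \Phi_R(F,G)=\min\{\Phi(F,G),RF,RG\}.
\]
The function $\Phi_R$ is nondecreasing and $R$-Lipschitz in each variable. It equals $\Phi$ when $4/R\le F/G\le R/4$.

\begin{thm}\label{thm:bm}
Let $\lambda\in\CC$ be transcendental, let $A,B,C\subseteq\CC$ be finite and non-empty, and let $D\ge1+\log(1+\log|A|+\log|B|)$. Suppose that $|C+\lambda C|\le e^D|C|$, and that $(a-a')(b-b')\in C$ for at least an $e^{-D}$ fraction of the quadruples $(a,a',b,b')\in A^2\times B^2$. Then, for every $R\ge4$,
\[
\log|C|\ \ge\ \Phi_R(\log|A|,\log|B|)-O_R(D).
\]
\end{thm}

The function $\Phi$ is sharp, as Section~\ref{sec:overview} shows. For rational $\lambda$, intervals of integers give $\log|C|\approx\log|A|+\log|B|$, which is the bound that the Szemer\'edi--Trotter theorem supplies. The transcendental coefficient therefore adds the term $2\sqrt{\log|A|\log|B|}$. It is essential for Theorem~\ref{thm:main} that the error is linear in $D$.

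Sets with small $|C+\lambda C|$ were studied by Konyagin and {\L}aba~\cite{kl}, whose examples also lie in $\ZZ[\lambda]$, and by Conlon and Lim~\cite{cl}. Using a valuation to bring the Brunn--Minkowski inequality to bear on products is the idea behind Newton--Okounkov bodies~\cite{kk,lm}. Our peeling argument is an entropy analogue of Lovett's proof that analytic rank decreases under restriction~\cite{lovett}. Our staircase argument adapts the one-dimensional method of Henstock and Macbeath~\cite{hm}. Lemma~\ref{lem:thin} is a relative of the skew dimension bounds in~\cite{gmt}.

The construction needs a transcendental coefficient and sets with many elements. We do not know whether irrational values occur for families defined over $\QQ$, or for families of pairs.

\section{Proof overview and organization}\label{sec:overview}

For $r\ge0$ consider the box
\[
P(r)=\Big\{\sum_{0\le j<r}a_j\lambda^j:\ a_j\in\ZZ,\ |a_j|\le e^r\Big\}.
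\]
We have $\log|P(r)|=r^2+O(r+1)$ and $|P(r)+\lambda P(r)|\le e^{O(r+1)}|P(r)|$. Degrees and logarithmic heights both add under multiplication, so
\begin{equation}\label{eq:box}
P(r)\cdot P(r')\subseteq P\big(r+r'+O(\log(2+r))\big).
\end{equation}
This shows that $\Phi$ cannot be improved in Theorem~\ref{thm:bm}.

It also explains the irrational exponents. A set of $t$ scalars can be a box of radius $\sqrt{\log t}$. A set of $t$ vectors in $\RR^{20}$ can be a product of boxes of radius $\sqrt{(\log t)/20}$. The products of the scalars with the entries of the vectors then lie in a box of size $t^{(1+1/\sqrt{20})^2+o(1)}$. We prove in two steps that nothing does better.

\subsection{Step 1: The sum-product inequality}

A valuation with $v(\lambda)=1$ turns a finite set into a tree (Section~\ref{sec:val}). We compare one level of the tree of $A$ and one level of the tree of $B$ with the corresponding level of $C$, using the Szemer\'edi--Trotter theorem in the residue field. Summing along a suitable staircase of pairs of levels gives $\Phi$. The errors are the increments of a single monotone function, so they add up to $O(D)$. This is carried out in Section~\ref{sec:bm}.

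\subsection{Step 2: From the inequality to set systems}

In Section~\ref{sec:systems} we attach a system of quadratic equations to a finite-dimensional optimization problem, which we call a template. The linear part of the equations penalizes sets that are not nearly closed under addition and multiplication by $\lambda$. Repeating the equations many times makes this penalty outweigh the error $O(D)$, and we obtain the exact exponent. In Section~\ref{sec:mainproof} we realize algebraic numbers by templates and prove Theorem~\ref{thm:main}. Appendix~\ref{app} states the known results that we use.

Logarithms are natural, random variables have finite support, and $H$ denotes Shannon entropy.

\section{Entropy along a valuation}\label{sec:val}

Fix a transcendental $\lambda$. Extend the $\lambda$-adic valuation of $\QQ(\lambda)$ to a valuation $v:\CC\to\QQ\cup\{\infty\}$. It is trivial on $\QQ$, so its residue field has characteristic zero.

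A \emph{ball of level $\gamma$} is a coset of $\{v\ge\gamma\}$. Its \emph{children} are the cosets of $\{v>\gamma\}$ that it contains. The \emph{branching number} of a finite set at $\gamma$ is the largest number of children of one ball of level $\gamma$ that the set meets. The set \emph{branches} at $\gamma$ if this number exceeds $1$.

Write $x_{<\gamma}$ for the ball of level $\gamma$ containing $x$, and $x_{\le\gamma}$ for the child containing $x$. If $X$ has law $\mu$, put
\[
\iota^\mu_\gamma(x)=\log\frac{\mu(x_{<\gamma})}{\mu(x_{\le\gamma})},\qquad
f_X(\gamma)=\EE\,\iota^\mu_\gamma(X)=H(X_{\le\gamma}\mid X_{<\gamma}).
\]
Only finitely many levels contribute, and we have $\sum_\gamma\iota_\gamma^\mu(x)=-\log\mu(x)$ and $\sum_\gamma f_X(\gamma)=H(X)$. If $X$ and $U$ are independent, then
\begin{equation}\label{eq:mono}
f_{X+U}(\gamma)\ \ge\ H\big((X+U)_{\le\gamma}\mid X_{<\gamma},U_{<\gamma}\big)\ \ge\ \max\{f_X(\gamma),f_U(\gamma)\}.
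\end{equation}

\begin{lem}\label{lem:thin}
Let $T\subseteq\CC$ be finite and non-empty with $|T+\lambda T|\le e^D|T|$, where $D\ge1$. There are a set $S$ of $O(D)$ levels and a random finite set $\Omega\subseteq\CC$ such that:
\begin{enumerate}[label=(\alph*)]
\item each point of $T$ lies in $\Omega$ with probability at least $e^{-O(D)}$;
\item $\Omega$ branches only at levels in $S$, with branching numbers at most $e^{O(D)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z,Z'$ be independent and uniform on $T$, and put $f=f_Z$. If $U$ is independent of $Z$ and supported on $T$ or on $\lambda T$, then Fact~\ref{fact:ruzsa} gives
\begin{equation}\label{eq:absorb}
\sum_\gamma\big(f_{Z+U}(\gamma)-f(\gamma)\big)=H(Z+U)-H(Z)=O(D).
\end{equation}
All terms on the left are non-negative by~\eqref{eq:mono}.

Taking $U=\lambda Z'$ gives $\sum_\gamma(f(\gamma-1)-f(\gamma))_+=O(D)$. Since $f$ has finite support, $\max f=O(D)$. Next take $U$ uniform on $n$ points of $T$ in distinct children of one ball of level $\gamma$. Then $\log n\le f(\gamma)+O(D)=O(D)$. So all branching numbers of $T$ are at most $e^{O(D)}$.

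Finally take $U=Z'$ and fix $\gamma$. Let $p,p'$ be the laws of $Z_{\le\gamma},Z'_{\le\gamma}$ given $Z_{<\gamma},Z'_{<\gamma}$. They are independent, identically distributed random laws on cosets of the torsion-free group $\{v\ge\gamma\}/\{v>\gamma\}$, and $\EE H(p)=f(\gamma)$. Put $d=H(p*p')-\frac12H(p)-\frac12H(p')$. By~\eqref{eq:mono}, $\EE d\le f_{Z+Z'}(\gamma)-f(\gamma)$. By Fact~\ref{fact:gmt}, there is an absolute $c>0$ such that $d\ge cH(p)$ when $H(p')\le2$, and $d\ge c$ otherwise. Hence $\EE d\ge c\min\{f(\gamma),1\}$, and~\eqref{eq:absorb} yields
\[
\sum_\gamma\min\{f(\gamma),1\}=O(D).
\]

Let $S=\{\gamma:f(\gamma)\ge1\}$, so $|S|=O(D)$. In each ball meeting $T$ whose level is outside $S$, independently keep one child, chosen with probability proportional to its share of $T$. By Jensen's inequality, the expected number of surviving points is at least $|T|\exp(-\sum_{\gamma\notin S}f(\gamma))\ge e^{-O(D)}|T|$. Fix an outcome $T'$ with this many points. Take $\Omega=T'+s$, with $s$ uniform on $T-T'$. A given point of $T$ lies in $\Omega$ with probability $|T'|/|T-T'|\ge e^{-O(D)}$.
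\end{proof}

\section{A Brunn--Minkowski inequality for products}\label{sec:bm}

In this section $R\ge4$ is fixed, and implied constants may depend on it. For finite non-empty $A,B,C\subseteq\CC$, define
\[
\bias_C(A,B)=\PP\big(z+(a-a')(b-b')\in C\big),
\]
where $a,a'\in A$, $b,b'\in B$ and $z\in C$ are uniform and independent. Let $\kappa=\kappa(R)\ge4$ be the constant provided by Lemma~\ref{lem:local} below.

\begin{defn}[Trees]
A \emph{tree} is a finite non-empty set $A$, together with levels $\alpha_1<\dots<\alpha_p$ and reals $k_1,\dots,k_p\ge0$, such that $A$ branches only at these levels and has branching number at most $e^{k_i}$ at $\alpha_i$. Thus $\sum k_i\ge\log|A|$. Its \emph{weight} is
\[
\wt(A)=\log|A|-\kappa\Big(p+\sum_ik_i-\log|A|\Big)-\max_ik_i .
\]
\end{defn}

\begin{prop}\label{prop:trees}
If $A,B$ are trees with $\bias_C(A,B)\ge e^{-D}$, then
\[
\log|C|\ge\Phi_R\big((\wt(A)-2\kappa D)_+,\ (\wt(B)-2\kappa D)_+\big).
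\]
\end{prop}

We prove this in the next three subsections. Let $(\alpha_i,k_i)_{i\le p}$ and $(\beta_j,l_j)_{j\le q}$ be the data of $A$ and $B$. We may assume $p,q\ge1$, and we put $\alpha_{p+1}=\beta_{q+1}=\infty$.

\subsection{Peeling}

Let $(X,X',Y,Y',Z,Z')$ be uniform on the set of solutions in $A^2\times B^2\times C^2$ of
\begin{equation}\label{eq:main}
Z'-Z=(X-X')(Y-Y').
\end{equation}
This set has two symmetries. One exchanges $(X,Z)$ with $(X',Z')$, and the other exchanges $(Y,Z)$ with $(Y',Z')$. The joint entropy is at least $2\log|A|+2\log|B|+\log|C|-D$ and at most $2H(X)+2H(Y)+H(Z)$. In particular,
\begin{equation}\label{eq:marg}
H(X)\ge\log|A|-D,\qquad H(Y)\ge\log|B|-D.
\end{equation}

A \emph{coupling} is any law on the solution set with these same six marginals. It has \emph{type $(i,j)$} if $v(X-X')\ge\alpha_i$ and $v(Y-Y')\ge\beta_j$ almost surely. Couplings of each type exist, since we may take $X=X'$, $Y=Y'$ and $Z=Z'$. Let $E(i,j)$ be the largest entropy of a coupling of type $(i,j)$. By concavity it is attained by a coupling invariant under both symmetries, which we call \emph{optimal}. Define
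\[
\Def(i,j)=2H(X)-H(X_{<\alpha_i})+2H(Y)-H(Y_{<\beta_j})+H(Z)-E(i,j),
\]
where $X_{<\infty}=X$. Subadditivity gives $\Def(i,j)\ge0$, and the uniform coupling shows that $\Def(1,1)\le D$. Put
\[
\Delta_{ij}=\Def(i,j)-\Def(i+1,j),\qquad \Delta'_{ij}=\Def(i,j)-\Def(i,j+1).
\]

\begin{lem}\label{lem:peel}
Take an optimal coupling of type $(i,j)$, and let $Z^\circ$ be either $Z$ or $Z'$. If $i\le p$, then $\Delta_{ij}\ge0$ and
\[
H(X'_{\le\alpha_i}\mid X,Y,Y',Z^\circ)\ge f_X(\alpha_i)-\Delta_{ij}.
\]
If $j\le q$, then $\Delta'_{ij}\ge0$ and $H(Y'_{\le\beta_j}\mid X,X',Y,Z^\circ)\ge f_Y(\beta_j)-\Delta'_{ij}$.
\end{lem}

\begin{proof}
Put $x=X_{\le\alpha_i}$ and $W=Z+X(Y-Y')=Z'+X'(Y-Y')$. The tuple $T=(Y,Y',W,X_{<\alpha_i})$ is fixed by the first symmetry, so $H(X'\mid T)=H(X\mid T)$. Hence
\begin{align*}
E(i,j)&=H(T)+H(X'\mid T)+H(X\mid X',T)\\
&\le H(T)+H(X\mid T)+H(X\mid x,T)+H(x\mid X',T).
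\end{align*}
Replace $(X',Z')$ by a conditionally independent copy of $(X,Z)$ given $(x,T)$. The result is a coupling of type $(i+1,j)$, because $A$ does not branch between $\alpha_i$ and $\alpha_{i+1}$. Its entropy is $H(T)+H(X\mid T)+H(X\mid x,T)$. Thus $E(i+1,j)\ge E(i,j)-H(x\mid X',T)$, which says that
\[
\Delta_{ij}\ge f_X(\alpha_i)-H(x\mid X',T)\ge0 .
\]
The tuples $(X',T)$ and $(X',Y,Y',Z')$ determine each other. Applying the two symmetries gives the first assertion. The second follows by exchanging the roles of $A$ and $B$.
\end{proof}

\subsection{The local inequality}

For $i\le p$ and $j\le q$, put
\[
u_{ij}=k_i-f_X(\alpha_i)+\Delta_{ij}+1,\qquad u'_{ij}=l_j-f_Y(\beta_j)+\Delta'_{ij}+1.
\]

\begin{lem}\label{lem:local}
There is $\kappa=\kappa(R)$ such that, for all $i\le p$, $j\le q$ and $\theta\in[1/R,1-1/R]$,
\[
f_Z(\alpha_i+\beta_j)\ \ge\ \min\Big\{\frac{k_i-\kappa u_{ij}}{\theta},\ \frac{l_j-\kappa u'_{ij}}{1-\theta}\Big\}.
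\]
\end{lem}

\begin{proof}
Work in an optimal coupling of type $(i,j)$ and drop the subscripts. Put $n=\alpha+\beta$ and $h=f_Z(n)$. Write $x'=X'_{\le\alpha}$, $y'=Y'_{\le\beta}$, $z=Z_{\le n}$ and $z'=Z'_{\le n}$. Note that $Z_{<n}=Z'_{<n}$. We may assume $k>\kappa u$ and $l>\kappa u'$, since $h\ge0$.

\emph{The unbalanced case.} Let $\varepsilon=\PP(v(Y-Y')>\beta)$. By Lemma~\ref{lem:peel},
\[
l-u'+1\le H(y'\mid Y)\le\log2+(1-\varepsilon)l,
\]
so $\varepsilon\le u'/l\le1/4$. When $v(Y-Y')=\beta$, equation~\eqref{eq:main} determines $x'$ from $z'$ and $(X,Y,Y',Z)$. Therefore
\[
k-u\le H(x'\mid X,Y,Y',Z)\le H(z'\mid Z)+\varepsilon k\le h+k/4,
\]
and $h\ge k/2$. In the same way $h\ge l/2$. This proves the lemma if $k\ge2Rl$ or $l\ge2Rk$.

\emph{The balanced case.} Now let $k$ and $l$ be within a factor $2R$ of each other. Condition on $\omega=(X,Y,Z_{<n})$. Then $x'$ takes at most $e^k$ values and $y'$ takes at most $e^l$ values. After rescaling, the variables $x',y',z,z'$ correspond to residues $\bar x,\bar y,\bar z,\bar z'$ with $\bar z'=\bar z+\bar x\bar y$. So each outcome is an incidence between a point $(x',z)$ and a line $(y',z')$ over the residue field.

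Define the random variables
\[
\iota=-\log\PP(x',y',z\mid\omega),\qquad r=-\log\PP(z\mid\omega),\qquad r'=-\log\PP(z'\mid\omega).
\]
We also have $\iota=-\log\PP(x',y',z'\mid\omega)$. Put $L=k+l+r-\iota$ and $L'=k+l+r'-\iota$. The chain rule and Lemma~\ref{lem:peel} give
\[
\EE\iota\ge\EE r+(l-u'+1)+(k-u+1),
\]
so $\EE L\le u+u'-2$. Summing over the possible triples $(x',y',z)$ gives $\EE e^{-L}\le1$, so the negative part of $L$ has mean at most $1$. Hence $\EE|L|\le u+u'$. The same argument gives $\EE|L'|\le u+u'$.

Fix $\omega$, a real $s\ge0$ and an integer $m\ge0$. Consider the outcomes with $|L|,|L'|\le s$ and $\lfloor r\rfloor=m$. Each has conditional probability at most $e^{-k-l-m+s}$. On these outcomes $z$ takes at most $e^{m+1}$ values. Since $r'=r+L'-L$, the variable $z'$ takes at most $e^{m+1+2s}$ values. So they involve at most $e^{k+m+1}$ points and $e^{l+m+1+2s}$ lines. By Fact~\ref{fact:st}, their total conditional probability is
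\[
O\Big(e^{3s}\big(e^{(m-k-l)/3}+e^{-k}+e^{-l}\big)\Big).
\]
Let $0\le\tau\le k+l$ and sum over $m\le k+l-\tau$. Since $\min\{k,l\}\ge(k+l)/(2R+1)$, the sum is $O(e^{3s-4c\tau})$ with $c=1/(16R+8)$. Taking $s=c\tau$, we find
\[
\PP(k+l-r\ge\tau)\le\PP(|L|+|L'|>c\tau)+O(e^{-c\tau}).
\]
Integrating over $\tau$ and using $u,u'\ge1$ gives $k+l-\EE r=O(u+u')$. Now $\EE r=H(z\mid\omega)\le h$. So, for $\kappa$ large enough, $h\ge(k-\kappa u)+(l-\kappa u')$. The right side is a convex combination of the two terms in the required minimum.
\end{proof}

\subsection{Staircases}

\begin{proof}[Proof of Proposition~\ref{prop:trees}]
Put $a_{ij}=k_i-\kappa u_{ij}$ and $b_{ij}=l_j-\kappa u'_{ij}$. Let $F=\wt(A)-2\kappa D$ and $G=\wt(B)-2\kappa D$. We may assume $F,G>0$.

Suppose that $i\mapsto j(i)$ is nondecreasing. The steps $(i,j(i))\to(i+1,j(i))$ then lie on one monotone path, and $\Def$ is nonincreasing along it. So $\sum_i\Delta_{i,j(i)}\le D$. Together with~\eqref{eq:marg}, this gives
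\[
\sum_ia_{i,j(i)}\ge F+\max_ik_i .
\]
Since $a_{ij}\le k_i$, the sum is still at least $F$ if one term is omitted. The analogous statement holds for $b_{ij}$ and $G$.

For $\theta\in[1/R,1-1/R]$, call a cell $(i,j)\in[p]\times[q]$ an \emph{$A$-cell} if $a_{ij}/\theta\le b_{ij}/(1-\theta)$, and a \emph{$B$-cell} if the reverse inequality holds. A cell may be both. By Lemma~\ref{lem:local}, $f_Z(\alpha_i+\beta_j)$ is at least $a_{ij}/\theta$ at an $A$-cell and at least $b_{ij}/(1-\theta)$ at a $B$-cell. Along a monotone path the levels $\alpha_i+\beta_j$ are distinct, so these values of $f_Z$ sum to at most $H(Z)\le\log|C|$.

A \emph{forward path} starts at $(1,1)$. It increases $i$ by one from an $A$-cell, or $j$ by one from a $B$-cell, until it leaves the grid. Let $\Theta_A$ be the set of $\theta$ for which some forward path leaves through $i=p+1$. Define $\Theta_B$ in the same way using $j=q+1$. These sets are closed and cover the interval.

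If $1/R\in\Theta_A$, then the path leaves every row $i$ from an $A$-cell, and $\log|C|\ge RF$. If $1-1/R\in\Theta_B$, then similarly $\log|C|\ge RG$. Otherwise both sets are non-empty, so some $\theta$ lies in both.

For this $\theta$, run a \emph{backward path} from $(p,q)$, decreasing $i$ from $A$-cells and $j$ from $B$-cells, until it leaves the grid. It joins two opposite sides of the grid. One of the two forward paths joins the other two sides, so these two paths share a cell $(i_0,j_0)$. Follow the forward path to this cell, and then the reversed backward path to $(p,q)$. This monotone path contains an $A$-cell for each $i\ne i_0$ and a $B$-cell for each $j\ne j_0$, and all these cells are distinct. Therefore
\[
\log|C|\ge\frac F\theta+\frac G{1-\theta}\ge(\sqrt F+\sqrt G)^2 .\qedhere
\]
\end{proof}

\subsection{Regularization}

Pigeonholing on the branching at each level loses more than $O(D)$. We avoid this by passing to a subset of $A+A$, whose extra size pays for the loss.

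\begin{lem}\label{lem:reg}
Let $D\ge1+\log(1+\log|A|)$. Suppose that $|C+\lambda C|\le e^D|C|$, that $\bias_C(A,B)\ge e^{-D}$, and that $|B|\ge4e^D$. Then there is a tree $A^*$ with
\[
\bias_C(A^*,B)\ge e^{-O(D)}\qquad\text{and}\qquad\wt(A^*)\ge\log|A|-O(D).
\]
\end{lem}

\begin{proof}
Put $\psi(x)=\PP(z+x(b-b')\in C)$, with $z\in C$ and $b,b'\in B$ uniform and independent. This function is non-negative and positive definite, and $\psi(0)=1$. So
\[
\|\mu\|=\Big(\sum_{x,x'}\mu(x)\mu(x')\psi(x-x')\Big)^{1/2}
\]
is a translation-invariant seminorm on finitely supported measures. On non-negative measures it is monotone and at most the total mass. If $\mu$ is uniform on a set $A'$, then $\|\mu\|^2=\bias_C(A',B)$. We need two further properties.
\begin{enumerate}[label=(\roman*)]
\item $\|\mu*\mu\|\ge\|\mu\|^2$. Indeed, by Bochner's theorem $\|\mu\|^2$ is an average of $|\hat\mu|^2$, and Jensen's inequality applies.
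\item If $\mu\ge0$ and a random set $\Omega$ contains each point of its support with probability at least $\varepsilon$, then $\|\mu|_\Omega\|\ge\varepsilon\|\mu\|$ for some outcome. This follows from convexity and monotonicity.
\end{enumerate}
Call a non-negative measure \emph{heavy} if its norm is at least $e^{-O(D)}$. A measure on pairs is given the norm of its image under addition, and (ii) holds for this norm too.

\emph{Restricting the levels.} Let $\mu$ be uniform on $A$, and let $A_0$ be the set of $x\in A$ with $\sum_{x'}\mu(x')\psi(x-x')\ge e^{-D}/2$. By Cauchy--Schwarz, $\|\mu|_{A_0}\|\ge e^{-D}/2$. Choose $x'\in A$ and $b,b'\in B$ at random, and put $y=b-b'$. For each $x\in A_0$, with probability at least $e^{-D}/4$ we have $y\ne0$ and $(x-x')y\in C-C$. By (ii), after translating $A$, the restriction of $\mu$ to some set $A_1\subseteq y^{-1}(C-C)$ is heavy.

The set $T=y^{-1}(C+C-C-C)$ contains $A_1$ and $A_1+A_1$. By Fact~\ref{fact:ruzsa}, Lemma~\ref{lem:thin} applies to it with $O(D)$ in place of $D$, giving a set $S$ of $O(D)$ levels. Using (ii), shrink $A_1$ so that it branches only in $S$ and $\mu|_{A_1}$ is still heavy. The uniform law $\mu_1$ on $A_1$ is then heavy, and $F_1:=\log|A_1|\ge\log|A|-O(D)$.

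Put $\nu=\mu_1*\mu_1$. By (i) and (ii), $\nu|_\Omega$ is heavy for some outcome $\Omega$ of Lemma~\ref{lem:thin}. Let $\nu'$ be its normalization, and write
\[
\iota(x)=(\iota^{\mu_1}_\gamma(x))_{\gamma\in S},\qquad\iota'(u)=(\iota^{\nu'}_\gamma(u))_{\gamma\in S}.
\]
The entries of $\iota(x)$ sum to $F_1$. Those of $\iota'(u)$ sum to $-\log\nu'(u)\le-\log\nu(u)$.

\emph{Comparing a sum with its summands.} Start with the restriction of $\mu_1\otimes\mu_1$ to the pairs $(x_1,x_2)$ with $u=x_1+x_2\in\Omega$. It is heavy. For fixed $x_2$ we have
\[
\sum_{x_1:\,u\in\Omega}\mu_1(x_1)\exp\sum_{\gamma\in S}\big(\iota_\gamma(x_1)-\iota'_\gamma(u)\big)_+
=\sum_{x_1:\,u\in\Omega}\ \prod_{\gamma\in S}\max\big\{e^{-\iota_\gamma(x_1)},e^{-\iota'_\gamma(u)}\big\}\le2^{|S|},
\]
because the maxima sum to at most $2$ over the children of any ball. The same holds with $x_1$ and $x_2$ exchanged. By Markov's inequality, we can discard pairs of total mass at most half the norm so that both sums of positive parts are $O(D)$ on the remaining pairs.

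The integer $\delta=\lfloor-\log\nu(u)-F_1\rfloor$ lies in $[0,F_1]$. Since $1+F_1\le e^D$, we may fix its value and keep a heavy measure. Every remaining pair now satisfies
\[
|\iota'(u)-\iota(x_1)|_1\le\delta+O(D),\qquad|\iota'(u)-\iota(x_2)|_1\le\delta+O(D).
\]
Discard the $x_1$ whose remaining partners have $\mu_1$-measure less than half the current norm. A random $x_0\in A_1$ is a partner of each surviving $x_1$ with probability at least $e^{-O(D)}$. By (ii), we may fix $x_0$ and keep only those pairs whose first entry is a partner of $x_0$. Let $U$ be the set of their sums. Then $\nu|_U$ is heavy, and
\[
|\iota'(u)-\iota(x_0)|_1\le3\delta+O(D)\qquad\text{for all }u\in U.
\]

\emph{Choosing the tree.} Put $\varepsilon=1/(3+3\kappa)$. An $\ell^1$-ball of radius $\varrho$ in $\RR^S$ contains at most $e^{\varepsilon\varrho}O(1/\varepsilon)^{|S|}$ integer points. So the vectors $(\lfloor\iota'_\gamma(u)\rfloor)_{\gamma\in S}$ partition $U$ into $M\le e^{3\varepsilon\delta+O(D)}$ classes. By the triangle inequality, some class $A^*$ satisfies
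\[
\|\nu|_{A^*}\|\ge\tfrac12\|\nu|_U\|\,\big(\nu(A^*)+1/M\big).
\]
On $A^*$ the measure $\nu$ is constant up to a factor $e$, so the uniform law on $A^*$ is heavy. Also $\nu(A^*)\ge\|\nu|_{A^*}\|\ge e^{-O(D)}/M$. Each point of $A^*$ has $\nu$-mass at most $e^{-F_1-\delta}$, so
\[
\log|A^*|\ge F_1+\delta-3\varepsilon\delta-O(D).
\]
Let $(n_\gamma)$ be the integer vector defining $A^*$. A child of a ball of level $\gamma\in S$ that meets $A^*$ has conditional $\nu'$-probability greater than $e^{-n_\gamma-1}$. Also $A^*\subseteq\Omega$. So $A^*$ is a tree with levels $S$ and $k_\gamma=\min\{n_\gamma+1,O(D)\}$, and $\sum k_\gamma\le F_1+\delta+O(D)$. Hence
\[
\wt(A^*)\ge F_1+\delta-3\varepsilon(1+\kappa)\delta-O(D)\ge\log|A|-O(D).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bm}]
Let $C_0=C\cup\{0\}$ and $C^*=C_0+C_0$. By Fact~\ref{fact:ruzsa}, both $|C^*|$ and $|C^*+\lambda C^*|$ are at most $e^{O(D)}|C|$. Since $C_0\subseteq C^*$ and $C_0+C\subseteq C^*$, we have $\bias_{C^*}(A,B)\ge e^{-O(D)}$.

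For any constant $K$, the theorem is trivial if $\min\{\log|A|,\log|B|\}\le KD$. So we may assume the opposite with $K$ large. Apply Lemma~\ref{lem:reg} to replace $A$ by a tree $A^*$, noting that $\log|A^*|\ge\wt(A^*)$. Apply it again, with the roles exchanged, to replace $B$. Proposition~\ref{prop:trees} and the Lipschitz property of $\Phi_R$ complete the proof.
\end{proof}

\section{Templates and their set systems}\label{sec:systems}

\subsection{Templates}

Besides $\Phi$ and $\Phi_R$ we use the cruder function $\Phi^0_R(F,G)=\min\{\max\{F,G\},RF,RG\}$. All three are nondecreasing and homogeneous of degree one.

\begin{defn}[Templates]
A \emph{template} consists of a finite set $\Lambda$ of \emph{letters}, a partition of $\Lambda$ into \emph{types} $\Lambda_\tau$, and a list of non-empty \emph{groups} $E_1,\dots,E_c\subseteq\Lambda^2$. Put
\[
\Psi(s)=\sum_{r=1}^c\ \max_{(k,l)\in E_r}\Phi(s_k,s_l),
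\]
and define $\Psi_R$ and $\Psi_R^0$ in the same way from $\Phi_R$ and $\Phi^0_R$. These functions are minimized over the $s\in\RR_{\ge0}^\Lambda$ with $\sum_{k\in\Lambda_\tau}s_k=1$ for every type.

The \emph{value} of the template is $\rho=\min\Psi$. The template is \emph{exact} if $\min\Psi_R=\rho$ for large $R$. It is \emph{admissible} if, in addition, $\rho>0$ and $\min\Psi^0_R\ge2\rho/3$ for large $R$.
\end{defn}

All three minima add under disjoint unions of templates.

\begin{example}\label{ex:star}
The \emph{$a$-star} has one type with a single letter, one type with $a$ letters, and one group pairing the single letter with each of the others. It is exact with value $(1+1/\sqrt a)^2$, and $\min\Psi^0_R=1$ for $R\ge4a$. It is admissible when $a\ge20$.
\end{example}

We attach quadratic forms to a template as follows. Let $n$ be a large multiple of $|\Lambda|$. Take an index set $I=\bigsqcup_\tau I_\tau$ with $|I_\tau|=n$, and vectors of variables $x_i=(x_{i,k})_{k\in\Lambda_\tau}$ for $i\in I_\tau$. Choose forms $B=(B_1,\dots,B_c)$, each a sum of monomials $x_{i,k}x_{j,l}$ with $i\ne j$, such that:
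\begin{enumerate}[label=(B\arabic*)]
\item each pair $\{i,j\}$ occurs in at most one monomial of all the forms together, and $x_{i,k}x_{j,l}$ occurs in $B_r$ only if $(k,l)$ or $(l,k)$ lies in $E_r$;
\item if $(k,l)\in E_r$, and $I',I''$ are sets of at least $n/|\Lambda|$ indices of the types of $k$ and $l$, then $x_{i,k}x_{j,l}$ occurs in $B_r$ for some $i\in I'$ and $j\in I''$.
\end{enumerate}
To find such forms, give each pair $\{i,j\}$ an independent random orientation and a random label $(r,k,l)$ with $(k,l)\in E_r$. Include the corresponding monomial if the types match. Each of the $e^{O(n)}$ instances of (B2) fails with probability at most $e^{-c'n^2}$, for some $c'>0$.

Let $\mathsf T_1,\dots,\mathsf T_M$ be templates. There is one \emph{block} $b=(j,d)$ for each $j\in[M]$ and $d\in[4]$. It carries the template $\mathsf T_j$, with $c_b$ groups, and its own copies $I_b$ and $B_b$ of the index set and forms. We call $d=d(b)$ the \emph{class} of $b$ and of each index in $I_b$. Identify $\bigsqcup_bI_b$ with $[N]$.

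The $i$th \emph{coordinate} is $u_i=(x_i,(z_{i,b})_b)$, where $b$ runs over all blocks and $z_{i,b}\in\CC^{c_b}$. Put
\[
\w_1=(1,0),\qquad\w_2=(0,1),\qquad\w_3=(1,1),\qquad\w_4=(1,\lambda).
\]
Let $\mathcal Y$ be the variety of all $(u_1,\dots,u_N)$ satisfying
\begin{equation}\label{eq:system}
\sum_{i=1}^N\w_{d(i)}\otimes z_{i,b}+\w_{d(b)}\otimes B_b\big((x_i)_{i\in I_b}\big)=0\qquad\text{for every block }b.
\end{equation}
Pad the $u_i$ with zeros to a common length, and define
\[
\cS=\big\{\{(u_1,1),\dots,(u_N,N)\}:u\in\mathcal Y\big\}.
\]
For real $\lambda$, the real points of $\mathcal Y$ give a semialgebraic set system in the same way.

\begin{thm}\label{thm:exponent}
Fix a finite list of admissible templates and a real transcendental $\lambda$. Suppose that $M$ is large enough in terms of the list, and that $\mathsf T_1,\dots,\mathsf T_M$ come from the list and have total value $P$. Then, over both $\RR$ and $\CC$,
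\[
\pi_\cS(t)=t^{\,N-2+\frac2{1+4P}+o(1)}.
\]
\end{thm}

Taking every $\mathsf T_j$ to be the $20$-star gives $P=M(\frac{21}{20}+\frac1{\sqrt5})$, so this already yields an irrational VC-density.

\subsection{A single block}

Fix an admissible template with value $\rho$, index set $I$ and forms $B$. Consider a finite set of indices containing $I$ and divided into classes. Assume that $I$ lies in one class $d^*$ and that each class contains an index outside $I$.

Take the following random variables, independently for different indices. For $i\notin I$, the vector $z_i$ is uniform on a set of $e^{\zeta_i}$ points of $\CC^c$. For $i\in I$, the vector $x_i$ is uniform on a set of $e^{\xi_i}$ points. Given $x_i$, the vector $z_i$ is uniform on a set of $e^{\zeta_i}$ points, which may depend on $x_i$. Assume $\xi_i\le L$, where $L\ge3$. We treat two situations.
\begin{enumerate}[label=(\Roman*)]
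\item There are four classes, and $\sum_i\w_{d(i)}\otimes z_i+\w_{d^*}\otimes B(x)=0$ holds with probability $e^{-2Q}$.
\item There are three classes, and $\sum_ia_{d(i)}z_i+a_{d^*}B(x)=0$ holds with probability $e^{-Q}$, where the $a_d$ are non-zero scalars.
\end{enumerate}
Let $\zeta^{(d)}$ be the largest $\zeta_i$ with $i\notin I$ of class $d$. Put $\eta=\sum_d(Q-\zeta^{(d)})$ and $\xi=\min_{i\in I}\xi_i$.

\begin{lem}\label{lem:block}
In both situations, $\eta\ge0$ and $\zeta_i\le\zeta^{(d(i))}+2\eta$ for all $i$. This remains true if $I$ is empty and $B=0$. Moreover,
\[
Q\ge\rho\,\xi-O(\eta+\log L)\ \text{ in (I)},\qquad Q\ge\tfrac23\rho\,\xi-O(\eta+\log L)\ \text{ in (II)}.
\]
The implied constants depend only on the template and its forms.
\end{lem}

\begin{proof}
In (I), two vectors $z_i,z_j$ of different classes are determined by the other variables, so $\zeta_i+\zeta_j\le2Q$. Thus any two of the four numbers $Q-\zeta^{(d)}$ have non-negative sum. This gives $|Q-\zeta^{(d)}|\le\eta$, and then $\zeta_i\le Q+\eta$. In (II), we have $\zeta_i\le Q$ for every $i$. The first assertions follow.

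Put $D=\eta+\log L$. For each class $d$ choose an index outside $I$ attaining $\zeta^{(d)}$. Write $z^{(d)}$ for its variable and $C^{(d)}$ for its range.

For $i\in I$ and a letter $k$ of its type, sort the values of $x_{i,k}$ by the integer part of minus the logarithm of their probability. By pigeonholing we find integers $s_{i,k}\ge0$ and sets $V_{i,k}$ of values with two properties. Each value in $V_{i,k}$ has probability in $(e^{-s_{i,k}-1},e^{-s_{i,k}}]$. The event $\cE$, that the equation holds and $x_{i,k}\in V_{i,k}$ for all $i,k$, has at least $L^{-O(1)}$ times the probability of the equation.

\emph{Finding a structured set.} Consider (I). Call a value of $z^{(3)}$ \emph{popular} if the conditional probability of $\cE$ given this value is at least $\PP(\cE)/2$. Popular values account for at least half of $\cE$. The other variables determine $z^{(1)}$ and $z^{(2)}$, and $\PP(\cE)|C^{(1)}||C^{(2)}|\ge e^{-O(D)}$. So we can fix all variables except the four $z^{(d)}$ in such a way that an $e^{-O(D)}$ fraction of the pairs $(z^{(3)},z^{(4)})$ extend to a solution and have $z^{(3)}$ popular.

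For these pairs, $z^{(3)}+z^{(4)}$ lies in a fixed translate of $-C^{(1)}$, and $z^{(3)}+\lambda z^{(4)}$ lies in a fixed translate of $-C^{(2)}$. Fact~\ref{fact:bsg} gives a set $C\subseteq C^{(3)}$ of popular values and a set $C'\subseteq C^{(4)}$ such that $|C|$, $|C'|$, $|C+C'|$ and $|C+\lambda C'|$ are all $e^{Q+O(D)}$. By Fact~\ref{fact:ruzsa}(b),
\[
|C+\lambda C|\le|C+\lambda C'|\,|\lambda C+\lambda C'|/|C'|\le e^{O(D)}|C|.
\]

Choose $d'\in\{1,2\}\setminus\{d^*\}$, and apply to the equation a non-zero functional that vanishes on $\w_{d'}$. This gives $z^{(3)}=Z^*$, where $Z^*=aB(x)+\ell(z)$, the scalar $a$ is non-zero, and $\ell$ is linear and involves neither $z^{(3)}$ nor $z^{(d')}$. Those two variables are determined by the rest, and $C$ consists of popular values. Therefore
\begin{equation}\label{eq:popular}
\PP\big(Z^*\in C\text{ and }x_{i,k}\in V_{i,k}\text{ for all }i,k\big)
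\ge|C^{(3)}||C^{(d')}|\,\PP(\cE,\ z^{(3)}\in C)\ge e^{-O(D)}.
\end{equation}

In (II), number the classes $1,2,3$ and rescale so that $a_d=1$. Run the same argument on the pairs $(z^{(1)},z^{(2)})$, whose sums lie in a translate of $-C^{(3)}$. It gives $C\subseteq C^{(1)}$ with $|C|=e^{Q+O(D)}$ and $|C+C|\le e^{O(D)}|C|$. The probability on the left of~\eqref{eq:popular} is again at least $e^{-O(D)}$, where $Z^*$ is now the expression for $z^{(1)}$ given by the equation.

In both situations, \eqref{eq:popular} implies
\begin{equation}\label{eq:letters}
\log|V_{i,k}|=s_{i,k}+O(D),\qquad\sum_ks_{i,k}\ge\xi_i-O(D).
\end{equation}

\emph{Separating the groups.} Let $\tilde C=C+C-C-C$ and $C_r=\{y\in\CC:y\mathbf e_r\in\tilde C\}$, where $\mathbf e_1,\dots,\mathbf e_c$ is the standard basis. The product $\prod_rC_r$ lies in the $c$-fold sumset of $\tilde C$. By Fact~\ref{fact:ruzsa},
\begin{equation}\label{eq:fibres}
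\sum_r\log|C_r|\le Q+O(D).
\end{equation}
In (I), the set $\tilde C+\lambda\tilde C$ is covered by $e^{O(D)}$ translates of $C-C$. Each translate meets the line $\CC\mathbf e_r$ in at most $|C_r|$ points. Hence $|C_r+\lambda C_r|\le e^{O(D)}|C_r|$.

Suppose that $x_{i,k}x_{j,l}$ occurs in $B_r$. Take independent copies of $(x_i,z_i)$ and $(x_j,z_j)$. By two applications of Cauchy--Schwarz, the event in~\eqref{eq:popular} holds for all four combinations of originals and copies with probability at least $e^{-O(D)}$. By (B1), the alternating sum of the four values of $Z^*$ is
\[
a\,(x_{i,k}-x'_{i,k})(x_{j,l}-x'_{j,l})\,\mathbf e_r .
\]
So an $e^{-O(D)}$ fraction of the quadruples in $V_{i,k}^2\times V_{j,l}^2$ have their product of differences in $a^{-1}C_r$. In (I), Theorem~\ref{thm:bm} and~\eqref{eq:letters} give
\[
\log|C_r|\ge\Phi_R(s_{i,k},s_{j,l})-O(D).
\]
In (II) the same bound holds with $\Phi_R^0$. Indeed, it is trivial if either set has size $e^{O(D)}$. Otherwise we can fix a non-zero difference from one set and one point of the other, which shows that $|C_r|\ge e^{-O(D)}\max\{|V_{i,k}|,|V_{j,l}|\}$.

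For $k\in\Lambda_\tau$, let $s_k$ be the $(n/|\Lambda|)$th largest of the numbers $s_{i,k}$ with $i\in I_\tau$. Some $i\in I_\tau$ has $s_{i,k}\le s_k$ for all $k\in\Lambda_\tau$. So $\sum_{k\in\Lambda_\tau}s_k\ge\xi-O(D)$ by~\eqref{eq:letters}. By (B2) and~\eqref{eq:fibres}, $Q+O(D)$ is at least $\Psi_R(s)$ in (I), and at least $\Psi_R^0(s)$ in (II). Monotonicity, homogeneity and admissibility now give the lemma.
\end{proof}

\subsection{The shatter function}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
It suffices to prove the lower bound over $\RR$ and the upper bound over $\CC$.

\emph{Lower bound.} For each block take a minimizer $s$ of its function $\Psi$, and put $\varrho_{b,r}=\max_{(k,l)\in E_r}(\sqrt{s_k}+\sqrt{s_l})$. Then $\sum_{b,r}\varrho_{b,r}^2=4P$. Let $T$ be large. Choose every $x_{i,k}$ freely in the box $P(\sqrt{s_k}\,T)$. Set aside one index of class $1$ and one of class $2$. For all other $i$, choose the $r$th entry of $z_{i,b}$ freely in $P(\varrho_{b,r}T)$.

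The system~\eqref{eq:system} determines the remaining entries. By~\eqref{eq:box}, they lie in the boxes $P(\varrho_{b,r}T+O(\log T))$. We obtain $\exp((N+4P(N-2)+o(1))T^2)$ members of $\cS$ inside a set of $\exp((1+4P+o(1))T^2)$ points. The ratio of these exponents is $N-2+2/(1+4P)$, as required.

\emph{Upper bound.} Let $A$ be a set of $t$ points, and let $A_i$ be its part in the $i$th coordinate space. As in~\cite{bt}, sort the traces on $A$ by the set $J$ of coordinate spaces that they meet. For a given $J$, we must count the points of $\prod_{i\in J}A_i$ in the projection of $\mathcal Y$. If $|J|\le N-2$, there are at most $t^{N-2}$.

For the other cases, order the blocks. List the parts $z_{i,b}$ of $u_i$ in this order, inserting $x_i$ just before the part belonging to its own block. For $u\in A_i$ and each $m$, count the points of $A_i$ that share their first $m$ parts with $u$. Partition $A_i$ by the integer parts of the logarithms of these counts. There are $(\log t)^{O(1)}$ pieces, so we may replace each $A_i$ by one piece.

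Once the earlier parts are given, $x_i$ now has at most $e^{\xi_i}$ possible values and $z_{i,b}$ has at most $e^{\zeta_{i,b}}$. These bounds can be taken to be positive integers. Their product telescopes, so for some $L=\log t+O(1)$ we have
\[
\sigma_i:=L-\xi_i-\sum_b\zeta_{i,b}\ge0\qquad\text{for all }i.
\]

Suppose $J=[N]$, and count solutions one block at a time. For block $b$, take the choice of earlier variables that allows the most continuations. Enlarge the sets of possible values to the exact sizes above. We are then in situation (I) of Lemma~\ref{lem:block}, with parameters $Q_b$, $\eta_b$ and $\zeta_b^{(d)}$. Write $Q$, $\eta$ and $\zeta^{(d)}$ for their sums over $b$, and put $\sigma=\sum_i\sigma_i$. The number of solutions is at most $\exp(NL-\sigma-2Q)$.

By the first part of the lemma, each $i\in I_b$ satisfies
\[
\xi_i\ge L-\sigma_i-\zeta^{(d(b))}-2\eta_b .
\]
Insert this in the second part and sum over $b$. The blocks of each class have total value $P$, and $\sum_d\zeta^{(d)}=4Q-\eta$. Hence
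\[
Q\ge P(4L-4Q+\eta)-K(\sigma+\eta)-O(\log L),
\]
where $K$ depends only on the list of templates, and not on $M$. Take $M$ so large that $P\ge2K$. The terms in $\eta$ then have the favorable sign, and we obtain
\[
2Q+\sigma\ge\frac{8P}{1+4P}L-O(\log L).
\]
So there are at most $t^{N-2+2/(1+4P)+o(1)}$ solutions.

Finally, suppose that $J$ omits one index, of class $d_0$. Apply to~\eqref{eq:system} a non-zero functional that vanishes on $\w_{d_0}$. This removes all variables of class $d_0$, including the forms $B_b$ with $d(b)=d_0$. The coordinates of that class in $J$ have at most $t$ values each. The other coordinates satisfy one equation of type (II) for each block, where $I$ is empty if $d(b)=d_0$.

Repeat the previous argument with these three classes. The count is at most $\exp((N-1)L-\sigma-Q)$, where
\[
Q\ge\tfrac23P(3L-3Q+\eta)-K(\sigma+\eta)-O(\log L).
\]
Thus $Q+\sigma\ge\frac{2P}{1+2P}L-O(\log L)$. The resulting exponent is $N-2+1/(1+2P)$, which is less than $N-2+2/(1+4P)$.
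\end{proof}

\section{Proof of the main theorem}\label{sec:mainproof}

Fix a number field $\KK\subseteq\RR$ other than $\QQ$, and put $\cA=\KK\otimes_\QQ\RR$. We first show that templates can compute in $\KK$.

\begin{lem}\label{lem:pin}
For every positive $\gamma\in\KK$ there is an exact template with value $n_0+q\gamma$, for some $n_0\in\ZZ$ and some rational $q>0$.
\end{lem}

\begin{proof}
\emph{Isolating the real embedding.} Let $\beta>0$ generate $\KK$. We write $b$ for this element viewed in $\KK\subseteq\cA$, and keep $\beta$ for the real scalar. Let $\varphi_0:\cA\to\RR$ be the linear extension of the inclusion, and put $\mathfrak i=\ker\varphi_0$. For positive $u\in\KK$ and a linear functional $\varphi$ near $\varphi_0$, define
\[
g_u(\varphi)=\Phi\big(\varphi(u),\varphi(ub^2)\big)-\varphi\big(u(1+b)^2\big).
\]
Then $g_u(\varphi_0)=0$, and the derivative of $g_u$ at $\varphi_0$ in a direction $\psi$ is
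\[
\beta\psi(u)-2\psi(ub)+\beta^{-1}\psi(ub^2)=\beta^{-1}\psi\big(u(b-\beta)^2\big).
\]
We have $\cA\cong\RR\times\mathfrak i$, and $b-\beta$ is zero in the first factor and invertible in the second. So multiplication by $(b-\beta)^2$ maps the half-space $\{\varphi_0>0\}$ onto $\mathfrak i$. The positive elements of $\KK$ are dense in this half-space. Choose a finite set $U_0$ of them whose images have $0$ in the interior of their convex hull in $\mathfrak i$.

A functional vanishing at $1$ is determined by its restriction to $\mathfrak i$. Hence, for some $c>0$ and all $\varphi$ in a neighborhood $\mathcal N$ of $\varphi_0$ with $\varphi(1)=1$,
\begin{equation}\label{eq:isolate}
\max_{u\in U_0}g_u(\varphi)\ge c\,|\varphi-\varphi_0|.
\end{equation}
Fix $R\ge4$ and shrink $\mathcal N$ so that, on $\mathcal N$, the function $\Phi$ in each $g_u$ agrees with $\Phi_R$.

\emph{Imposing constraints.} Let $k,l,m$ be letters of a template. Add the group $\{(k,l),(m,m)\}$, and a group $\{(m',m')\}$ for each other letter $m'$ of the type of $m$. Since $\Phi_R(y,y)=4y$, this increases $\Psi_R$ by
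\[
4+\big(\Phi_R(s_k,s_l)-4s_m\big)_+ .
\]
We say that these groups \emph{impose} the constraint $\Phi_R(s_k,s_l)\le4s_m$, and call the second summand its \emph{violation}. With $k=l$ we can impose $s_k\le s_m$, and therefore equalities of letters.

We can then impose $ns_k=1$, using a new type of $n$ letters all equal to $k$. We can also impose an equation $\sum a_ks_k=\sum a'_ks_k$ with non-negative integer coefficients. For each side, introduce a type containing the appropriate number of copies of each letter and one slack letter, and equate the two slack letters. This also forces both sides to be at most $1$.

\emph{The template.} Choose a finite set $U$ of positive elements of $\KK$ that spans $\KK$ and contains:
\begin{itemize}
\item $1$ and $\gamma$;
\item $u$, $ub^2$ and $u(1+b)^2/4$, for each $u\in U_0$;
\item $q^+-y$ and $y-q^-$, for each $y$ in a $\QQ$-basis of $\KK$ and some rationals $q^-<y<q^+$.
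\end{itemize}
Take $q^\pm$ so close to $y$ that every functional $\varphi$ with $\varphi(1)=1$ that is non-negative on $U$ lies in $\mathcal N$.

For each $u\in U$, take a type with two letters, one of which is named $u$. Impose a basis of the rational linear relations among the elements of $U$, and the equation $ns_1=1$. For large $n$ the upper bounds by $1$ hold automatically. The solutions of these linear constraints then form a polytope $\mathcal P$, parameterized affinely by the functionals $\varphi$ just described, with $s_u=\varphi(u)/n$. Let $s^*\in\mathcal P$ correspond to $\varphi_0$.

Impose also $\Phi_R(s_u,s_{ub^2})\le4s_{u(1+b)^2/4}$ for each $u\in U_0$. Let $V(s)$ be the sum of all the violations, so $V(s^*)=0$. By~\eqref{eq:isolate}, $V$ is bounded below on $\mathcal P$ by a positive multiple of $|s-s^*|$. By Fact~\ref{fact:hoffman}, it is bounded below everywhere by a positive multiple of the distance to $\mathcal P$. Since $V$ is Lipschitz, it follows that $V(s)\ge c'|s-s^*|$ on the whole domain, for some $c'>0$.

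Repeat all the groups $m\ge4/c'$ times, and add the group $\{(\gamma,\gamma)\}$. Then $\Psi_R=n_0+mV+4s_\gamma$ for an integer $n_0$. Its minimum is attained at $s^*$ and equals $n_0+4\gamma/n$. Finally, $\Psi\ge\Psi_R$ with equality at $s^*$, so the template is exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\KK$ containing $\alpha$. Let $\mathcal G$ be the set of real numbers $g$ such that, for some integer $N$, a set system of the kind described in the theorem has shatter function $t^{g+N+o(1)}$ over both $\RR$ and $\CC$.

Given two such systems on disjoint ground sets, the unions $S\sqcup S'$ form another. Its shatter function lies between $\pi_\cS(\lfloor t/2\rfloor)\pi_{\cS'}(\lfloor t/2\rfloor)$ and $\pi_\cS(t)\pi_{\cS'}(t)$. So $\mathcal G$ is closed under addition. Combining with the family of singletons increases $N$ by one. It therefore suffices to show that $\alpha\in\mathcal G$.

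Let $\mathsf T$ be an exact template with value $\rho_0$, possibly the empty template. Let $\mathsf T'$ be its union with $\ell$ copies of the $100$-star. Let $\mathsf T''$ be the union of $\mathsf T'$ with the template that has one type of $16$ letters and the single group of all pairs $(k,k)$. Their values are $\rho-\frac14$ and $\rho$, where
\[
\rho=\rho_0+\tfrac{121}{100}\ell+\tfrac14 .
\]
Both are exact and have $\min\Psi_R^0\ge\ell$ for large $R$. So both are admissible once $\ell$ is large.

Apply Theorem~\ref{thm:exponent} to one copy of $\mathsf T'$ and $M-1$ copies of $\mathsf T''$. Then $1+4P=4M\rho$, so $1/(2M\rho)\in\mathcal G$ for all large $M$. By additivity, $\mathcal G$ contains every positive rational multiple of $1/\rho$. Taking $\mathsf T$ empty shows that $\QQ\subseteq\mathcal G$. Taking $\mathsf T$ from Lemma~\ref{lem:pin} shows the following. For every positive $\gamma\in\KK$, there are a rational $q>0$ and arbitrarily large rationals $n$ such that $\mathcal G$ contains all positive rational multiples of $(n+q\gamma)^{-1}$.

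Let $\mathcal C$ be the convex cone in $\cA/\RR$ generated by these elements $(n+q\gamma)^{-1}$. In the algebra $\cA$ we have
\[
n^2(n+q\gamma)^{-1}=n-q\gamma+O(1/n).
\]
So the closure of $\mathcal C$ contains $-\gamma$ for every positive $\gamma\in\KK$. Every element of $\KK$ has this form modulo $\QQ$. Thus $\mathcal C$ is dense, and being convex it is all of $\cA/\RR$.

By Carath\'eodory's theorem, the image of $\alpha$ is a non-negative combination of linearly independent generators of $\mathcal C$. All these vectors lie in $\KK/\QQ$, so the coefficients are rational. Hence $\alpha\in\mathcal G$.
\end{proof}

\appendix
\section{Combinatorial preliminaries}\label{app}

\begin{fact}[Pl\"unnecke--Ruzsa; see {\cite[Chapters 2 and 6]{tv}}]\label{fact:ruzsa}
Let $A,B,C$ be finite non-empty subsets of an abelian group.
\begin{enumerate}[label=(\alph*)]
\item If $|A+B|\le K|A|$, then $|kB-lB|\le K^{k+l}|A|$, where $kB$ denotes the $k$-fold sumset.
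\item $|A||B+C|\le|A+B||A+C|$.
\item If $|A+B|\le K|B|$, then $A$ is covered by at most $K$ translates of $B-B$.
\end{enumerate}
In particular, let $C\subseteq\CC^c$ satisfy $|C+\lambda C|\le e^D|C|$, with $\lambda\ne0$ and $D\ge1$. Then any sum of boundedly many sets $\pm C$ and $\pm\lambda C$ has size at most $e^{O(D)}|C|$. To see this, apply (a) to the pair $(\lambda C,C)$ and then to the pair $(C,C\cup\lambda C)$.
\end{fact}

\begin{fact}[Balog--Szemer\'edi--Gowers; see {\cite[Corollary 6.20]{tv}}]\label{fact:bsg}
Let $G\subseteq A\times B$ have at least $|A||B|/K$ edges, where $K\ge2$. There are $A'\subseteq A$ and $B'\subseteq B$, of density at least $K^{-O(1)}$, such that every $a\in A'$ and $b\in B'$ are joined by at least $K^{-O(1)}|A||B|$ walks of length three in $G$.

If $A$ and $B$ lie in a complex vector space, it follows that for every scalar $\mu$,
\[
|A'+\mu B'|\le K^{O(1)}\,\frac{|\{a+\mu b:(a,b)\in G\}|^3}{|A||B|}.
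\]
Indeed, each walk expresses $a+\mu b$ as an alternating sum of three such sums along edges.
\end{fact}

\begin{fact}[{\cite[Proposition 1.3]{gmt}}]\label{fact:gmt}
For independent random variables in an abelian group, put $d(X,Y)=H(X-Y)-\frac12H(X)-\frac12H(Y)$. There is an absolute $\varepsilon_0>0$ such that, if $d(X,Y)\le\varepsilon_0$, then $d(X,U)$ and $d(Y,U)$ are at most $12\,d(X,Y)$ for the uniform law $U$ on some finite subgroup.

In a torsion-free group this gives $d(X,Y)\ge\min\{\varepsilon_0,\max\{H(X),H(Y)\}/24\}$. In any abelian group we also have $d(X,Y)\ge\frac12|H(X)-H(Y)|$.
\end{fact}

\begin{fact}[\cite{toth,zahl}]\label{fact:st}
Any $m$ points and $n$ lines in $\CC^2$ have $O(m^{2/3}n^{2/3}+m+n)$ incidences. The same bound holds over every field of characteristic zero, since its finitely generated subfields embed in $\CC$.
\end{fact}

\begin{fact}[\cite{hoffman}]\label{fact:hoffman}
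If a finite system of real linear inequalities has a solution, then the distance from any point to the solution set is at most a constant times the sum of the violations at that point.
\end{fact}

\end{document}
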